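\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Hom}{Hom}

\title[Isomorphism and factorization of morphic subshifts]{Decidability of isomorphism and factorization between arbitrary morphic subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Durand and Leroy proved that factorization and isomorphism are decidable for minimal morphic subshifts, and asked whether minimality can be removed. We show that it can. Given two arbitrary morphic subshifts, we compute finitely many block maps from which all the others are obtained by shifting parts of the source independently. This decides factorization, embedding and isomorphism. On the way we prove that it is decidable whether two morphic sequences are equal (the HD0L $\omega$-equivalence problem), and whether the language of one is included in the language of the other.
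\end{abstract}

\maketitle

\section{Introduction}

When the members of a family of dynamical systems have finite descriptions, one would like to read from these descriptions whether two of them are isomorphic, or whether one is a factor of the other. For subshifts defined by substitutions, the first answers concerned constant length or Pisot substitutions \cite{CDK,CQY,ST}. Durand and Leroy \cite{DL} then decided both questions for all minimal morphic subshifts, and asked for an extension to the non-minimal case \cite[Section 10.2]{DL}. B\'eal, Perrin and Restivo \cite{BPR} pointed out that even the equality of two substitution subshifts was not known to be decidable. The later work known to us either keeps primitivity, in higher dimension \cite{CL}, or decides properties of a single subshift \cite{BPR,Bar}.

In this paper we remove the minimality assumption and put no other in its place. Our morphic subshifts (Section~\ref{ss:streams}) include the subshift generated by any morphic sequence and the subshift $X_\sigma$ of any endomorphism $\sigma$. Erasing letters, bounded letters and periodic points are allowed.

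\begin{theo}\label{th:main}
Given two morphic subshifts $X$ and $Y$, it is decidable whether there is a factor map from $X$ onto $Y$, whether $X$ embeds in $Y$, and whether $X$ and $Y$ are isomorphic.
\end{theo}

In the minimal case, factor maps have a computably bounded radius up to a power of the shift $S$ \cite[Theorem 1.3]{DL}. This fails in general. In the subshift generated by $\prod_n 10^n20^n$, one obtains automorphisms by moving the letter $1$ by any amount while leaving the letter $2$ in place. We show that this is the only obstruction.

Let $\Hom(X,Y)$ be the set of block maps from $X$ into $Y$. Let $L$ be a common period of the periodic points of $Y$, which are finite in number. For $f\in\Hom(X,Y)$, consider the points of $X$ whose image is not periodic. On this set, take the equivalence relation generated by ``$x'$ is in the orbit closure of $x$''. Its classes $N_1,\dots,N_d$ are the \emph{clusters} of $f$. For $k\in\Z^d$, let $f^{(k)}$ be equal to $S^{Lk_i}\circ f$ on $N_i$ and to $f$ elsewhere.

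\begin{theo}\label{th:hom}
Given two morphic subshifts $X$ and $Y$, one can compute block maps $f_1,\dots,f_s$ such that $\Hom(X,Y)$ consists exactly of the maps $f_j^{(k)}$. In particular, if $X$ has a dense orbit, every block map is some $S^n\circ f_j$.
\end{theo}

The second ingredient is the comparison of morphic sequences.

\begin{theo}\label{th:equal}
Given two morphic sequences $x$ and $y$, it is decidable whether $x=y$, and whether $\cL(x)\subset\cL(y)$. The inclusion of morphic subshifts is decidable. Hence so is the question whether a given local rule defines a factor map between two morphic subshifts.
\end{theo}

The first assertion is the HD0L $\omega$-equivalence problem. It was solved for purely morphic sequences by Culik and Harju \cite{CH} and for primitive morphisms by Durand \cite{Du12}. The general case is listed as open in \cite[Section 10.4]{DL} and \cite{Zan}. The inclusion of languages had been decided for automatic sequences and some purely morphic ones by Fagnot \cite{Fa1,Fa2}, and for uniformly recurrent sequences in \cite{DL}.

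We use the results of \cite{DL} as the base of an induction. Several tools extend known ones. The finiteness of the number of subsystems is known \cite{BSTY,BKK,BPR}, and we reprove it in the effective form we need. Lemma~\ref{lem:lift} extends a theorem of Holton and Zamboni \cite{HZ} on primitive substitutions; see \cite{Kr} for constant length. Theorem~\ref{th:ev} decides whether two HD0L sequences of words agree \emph{from some index on}. Agreement at all indices was decided in \cite{ER}, and the D0L case of our question in \cite{Cu}. Our proof combines generating series, as in the theory of Mahler functions, with the Perron tile lengths of self-similar tilings.

\subsection*{Organization of the paper}
Section~\ref{s:basic} collects definitions and known results. Section~\ref{s:structure} describes the orbit closures in a morphic subshift. Section~\ref{s:ev} treats the eventual equality of HD0L sequences. Theorem~\ref{th:equal} is proved in Section~\ref{s:equal}, and Theorems~\ref{th:main} and~\ref{th:hom} in Section~\ref{s:factor}. Section~\ref{s:open} mentions remaining problems.

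\section{Basic materials}\label{s:basic}

\subsection{Subshifts and block maps}

Subshifts are two-sided, and $\cL(\cdot)$ denotes the language. The two halves of a point $x$ are $x^-$ and $x^+$. We use the mirror image of any statement without comment. A \emph{block map} is a continuous map commuting with $S$, not necessarily onto. It is given by a local rule. Two distinct points form an \emph{asymptotic pair} if they agree on a half-line. A \emph{component} of a subshift is the orbit closure of one of its points, and such a point \emph{generates} it. For a set $V$ of letters, a word is \emph{$V$-free} if it contains no $V$-letter, that is, no letter of $V$.

\subsection{Streams and morphic subshifts}\label{ss:streams}

The phrase \emph{class by class} means: for large $n$, on each residue class modulo some computable integer, reindexed. A \emph{stream} is a sequence of words $g=(g_n)$ which, class by class, has the form $g_n=\phi\sigma^n(w)$ with $\phi$ a morphism and $\sigma$ an endomorphism. A \emph{ray} is a one-sided morphic sequence. Equivalently, it is an infinite product $wg_0g_1\cdots$ with $g$ a stream. A \emph{morphic point} is a two-sided sequence whose halves are rays.

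Let $\Omega(g)$ be the set of two-sided sequences all of whose factors occur in the words $g_n$. We call these sets \emph{morphic subshifts}. For a ray $x=\lim\phi\sigma^n(a)$ we put $\Omega(x)=\Omega((\phi\sigma^n(a))_n)$. This is the subshift generated by $x$ in the sense of \cite{DL}, and also the set of limit points of $x$. A block map $f$ defined on $\Omega(x)$ gives a ray $f(x)$, well defined up to finitely many letters.

The following facts are standard and effective; see \cite{AS,BR,Dek}.

\begin{enumerate}[(S1)]
\item Streams are closed under concatenation, interleaving and shifts of the index. If each $g_{n+1}(c)$, for $c$ in a finite set, is a fixed product of words $g_n(c')$ and of terms of given streams, then each $g(c)$ is a stream. The image of a stream in a finite monoid is eventually periodic. Streams and rays are closed under finite-state transductions with look-ahead, and in particular under local rules.

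\item Class by class, a stream is empty or has a \emph{presentation} $g_n=\phi\sigma^n(w)$ in which $\phi,\sigma$ are non-erasing and every letter descends from $w$. Taking a power, we always assume the following:
\begin{itemize}
\item $\sigma(c)$ and $\sigma^2(c)$ contain the same letters;
\item $\sigma^2(c)=\sigma(c)$ when $c$ is a bounded letter;
\item the maps giving the first and the last growing letter of $\sigma(c)$ are idempotent.
\end{itemize}
If $|g_n|$ is unbounded, the prefixes of $g_n$ then converge to a ray, and likewise the suffixes.

\item The number of $V$-letters in $g_n$ is, class by class, either a polynomial or asymptotic to $\alpha n^d\lambda^n$ with $\lambda>1$. Here $\alpha$ and $\lambda$ are computable algebraic numbers. For each $e\ge0$, the sum of the $e$-th powers of the positions of these letters is a linear recurrence sequence, since it is a combination of numbers of scattered subwords.
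\end{enumerate}

Thus orbit closures of morphic points, finite unions and block images of morphic subshifts, and the subshifts $X_\sigma$ are all morphic.

In a presentation, a letter $c$ is \emph{persistent} if it occurs in $\sigma(c)$. Two persistent letters are in the same \emph{family} if each occurs in the image of the other. A family $K$ either is a single letter occurring once in its image, or is \emph{exponential}. In the second case we may assume that $\sigma(c)$ has at least three $K$-letters for every $c\in K$, and that the maps giving the first and last of them are idempotent. We then put $X_K=\Omega((\sigma^n(c))_n)$.

\begin{lem}\label{lem:cut}
Let $g$ be a stream and $V$ a set of letters. Class by class, there are a non-erasing endomorphism $\tau$ on an alphabet $R$, streams $B(r)$ whose terms begin and end with $V$-letters, and $V$-free streams $G(r,i)$, such that
\begin{equation}\label{eq:cut}
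B_{n+1}(r)=B_n(r_1)\,G_n(r,1)\,B_n(r_2)\cdots G_n(r,l-1)\,B_n(r_l)\quad\text{when }\tau(r)=r_1\cdots r_l.
\end{equation}
Moreover $g_n$ is a fixed product of words $B_n(r)$ and of terms of $V$-free streams.
\end{lem}

\begin{proof}
Replacing $\phi$ by $\phi\sigma$, each letter $c$ is such that $\phi\sigma^n(c)$ has a $V$-letter for all $n$ or for none. Let $R$ be the set of letters of the first kind, and obtain $\tau$ from $\sigma$ by erasing the others. Write $\phi\sigma^n(r)=U_n(r)B_n(r)U'_n(r)$ with $U_n(r),U'_n(r)$ $V$-free and maximal. If $\sigma(r)$ begins with $pr_1$, where $p$ is $R$-free, then $U_{n+1}(r)=\phi\sigma^n(p)U_n(r_1)$. So $U(r)$ is a stream, and so is $U'(r)$. Put $G_n(r,i)=U'_n(r_i)\phi\sigma^n(v)U_n(r_{i+1})$, where $v$ separates $r_i$ from $r_{i+1}$ in $\sigma(r)$.
\end{proof}

We call $B_n(r)$ a \emph{block} of level $n$ and type $r$, and $G_n(r,i)$ a \emph{gap} of level $n$.

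\begin{lem}\label{lem:pieces}
Every ray $x$ can be written $wg_0g_1\cdots$, where $g$ is a product of streams called \emph{pieces}. Each unbounded piece consists of prefixes of the right half, or of suffixes of the left half, of a fixed point of the set $\Omega(x)$. This half is morphic.
\end{lem}

\begin{proof}
Write $x=\phi(a)\prod_n\phi\sigma^n(u)$, where $\sigma(a)=au$. Expanding the letters that are not persistent, $\sigma^n(u)$ becomes a fixed product of words $\sigma^{n-j}(c)$ with $c$ persistent. If $\sigma(c)=pcs$, split $\sigma^n(c)$ into $\sigma^{n-1}(p)\cdots pc$ and $s\cdots\sigma^{n-1}(s)$. These words are nested as $n$ grows, and their images occur infinitely often in $x$.
\end{proof}

Here and below, ``a fixed point of the set'' only means a point that does not depend on $n$.

\subsection{Linear recurrence sequences}

We use the Skolem--Mahler--Lech theorem in the following form, denoted (SML); see \cite{BM,BR}. Given a linear recurrence sequence $u$ of algebraic numbers, one can compute $M$ such that, on each class modulo $M$ and for every constant $\kappa$, the equation $u_n=\kappa$ holds either for all large $n$ or for finitely many $n$. One can decide whether $u$ is eventually constant on a class. We never need to locate sporadic solutions.

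\begin{lem}\label{lem:line}
Let $a(n)\sim\alpha n^d\lambda^n$ and $b(m)\sim\beta m^e\lambda'^m$ be lengths of streams, each exponential or polynomial of degree at least $2$. One can compute a rational line $D$ with the following property. For all $\kappa$ and $C$, the set of $n$ such that $a(n)-b(m)=\kappa$ for some $m\le Cn$ with $(n,m)\notin D$ has density zero.
\end{lem}

\begin{proof}
Suppose that both sequences are exponential, or both are polynomials of the same degree. Then the solutions satisfy $m=\rho n+\rho''\log n+\rho'+o(1)$, with $\rho,\rho',\rho''$ computable and independent of $\kappa$. It is decidable whether $\rho$ is rational and $\rho''=0$. If so, $m-\rho n$ lies in a discrete set and converges, which gives $D$. If not, $\rho n+\rho''\log n+\rho'$ can approach the integers only along a set of density zero.

In the other cases the solutions satisfy $m/n\to\infty$, which is excluded, or $m/n\to0$. The latter gives density zero because $a$ is eventually injective.
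\end{proof}

\subsection{The minimal case}

We use the following results.

\begin{enumerate}[(M1)]
\item Ultimate periodicity and uniform recurrence of a ray are decidable \cite{Du13a,Du13b}. A uniformly recurrent ray has finitely many derived sequences, that is, codings by the return words to its prefixes, and it is effectively primitive substitutive \cite{Du13b}. The equality of two such rays is therefore decidable \cite{Du12}.

\item An aperiodic minimal morphic subshift is effectively isomorphic to $X_\theta$, with $\theta$ primitive and proper \cite[Theorem 3.1]{DL}.

\item Such a subshift is linearly recurrent. It has linear complexity, no powers of large exponent, and finitely many orbits in asymptotic pairs. The return words to a word $u$ are bounded in number and have length comparable to $|u|$ \cite{DHS,Qu}. If $\theta$ is primitive and aperiodic, with dominant eigenvalue $\mu$, each point of $X_\theta$ has a unique decomposition into words $\theta^m(r)$. Whether such a word starts at a given position depends only on a window of radius $C\mu^m$, with $C$ computable \cite{Mo,DL17}.

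\item For minimal morphic subshifts $X$ and $Y$, one can decide whether $X=Y$ and compute all factor maps from $X$ to $Y$, up to powers of $S$. They form a finite list \cite[Theorems 1.3 and 1.4]{DL}.
\end{enumerate}

\subsection{Data of computation}

Streams, rays and morphic subshifts are given by their morphisms. Several algorithms enumerate finite objects until one passes a decidable test. In each case we prove that the enumeration stops.

\section{The structure of morphic subshifts}\label{s:structure}

\subsection{Components}

Suppose that, along a residue class, $g_n=\alpha_n\beta_n$ for streams $\alpha,\beta$, and that $\alpha_n\,.\,\beta_n$ converges to a two-sided sequence. We call this sequence, and each of its shifts, a \emph{germ} of $g$. Germs are morphic points of $\Omega(g)$.

\begin{prop}\label{prop:comp}
The subshift $\Omega(g)$ has finitely many components, and one can compute finitely many germs of $g$ that generate all of them. For a presentation $\phi\sigma^n(w)$, all but countably many points of $\Omega((\sigma^n(w))_n)$ generate some $X_K$.
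\end{prop}

\begin{proof}
It suffices to treat $g_n=\sigma^n(w)$. Consider the following germs:
\begin{enumerate}
\item $\cdots\sigma(p)\,p\,.\,c\,s\,\sigma(s)\cdots$, where $\sigma(c)=pcs$ with $p,s$ non-empty;
\item $\lim\sigma^n(p)\,.\,\sigma^n(s)$, where $ps$ is $w$ or the image of a letter, and both $p$ and $s$ contain growing letters;
\item the periodic point with period word $\sigma(s)$, where $s$ is a non-empty word of bounded letters and $\sigma(c)$ ends with $cs$ or begins with $sc$, for a growing letter $c$.
\end{enumerate}
Each $X_K$ is generated by a germ of type (1). We show that every $y\in\Omega(g)$ generates some $X_K$ or is a shift of one of these germs.

Write $y$ as a limit of shifted words $\sigma^n(w)$. These are divided into tiles $\sigma^j(c)$. The \emph{level} of a boundary between two letters is the largest $j$ for which it separates two such tiles. Passing to a subsequence, we assume that each boundary has a constant level or a level tending to infinity, and that the tiles around the origin stabilize.

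If all levels are finite, then $y$ is an increasing union of tiles $\sigma^j(c_j)$, where $c_j$ occurs in $\sigma(c_{j+1})$. The letters $c_j$ eventually lie in one family. If it is exponential, $y$ generates $X_K$. Otherwise $y$ has type (1).

Now let the level of some boundary tend to infinity. If it stays at bounded distance from a boundary as in (2), then $y$ has type (2). Otherwise it lies, say, in the maximal run of bounded letters ending some tile $\sigma^j(b)$, and its distance to the end of this tile tends to infinity. The run has the form $s\,\sigma(s)^{j-2}\sigma(s')$, with $s$ as in (3). Boundaries near the start of the run have bounded level, so the distance to the start also tends to infinity. Thus $y$ has type (3).
\end{proof}

In particular, the language of a morphic subshift is computable.

Let $T$ be a component and $T_0$ the union of its proper subshifts. This is a finite union, so the set $T\setminus T_0$ of generating points is open in $T$. A \emph{marker} of $T$ is a word of $\cL(T)\setminus\cL(T_0)$.

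If some word of $\cL(T)$ occurs finitely often in a generating point, then a longer word occurs exactly once. The generating points then form one orbit, and we call $T$ \emph{isolated}. Otherwise $T$ is \emph{recurrent}. An infinite recurrent component has uncountably many generating points, as they form a locally compact set without isolated points.

A \emph{marking} of $T$ is a non-empty set $V$ of letters that are markers. One obtains a marking by flagging the occurrences of a marker, which replaces $T$ by an isomorphic subshift.

\subsection{Towers}

Let $T$ be an infinite recurrent component with a marking $V$. A \emph{tower} for $T$ is a system \eqref{eq:cut}, valid for all $n\ge0$, with the following properties.
\begin{itemize}
\item $\tau$ is primitive and $\Omega(B(r))=T$.
\item Each type $r$ determines two gap streams $G^-(r)$ and $G^+(r)$. When $\tau(r)=r_1\cdots r_l$, we have $G^-(r_1)=G^-(r)$, $G^+(r_l)=G^+(r)$ and $G^+(r_i)=G(r,i)=G^-(r_{i+1})$.
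\end{itemize}
We use two kinds of towers.

If $T$ is minimal, we replace it by $X_\theta$ as in (M2). We let $V$ be the whole alphabet, and take $\tau=\theta$, $B_n(r)=\theta^n(r)$ and empty gaps.

If $T$ is not minimal, we require each gap stream to have convergent prefixes and suffixes. Its lengths must be strictly increasing and have one of the forms in (S3) without passing to classes.

A point $y\in T$ containing a $V$-letter is a limit of shifted blocks. By compactness it has a \emph{parsing}: a two-sided sequence of level-$0$ blocks, whose types form a point of $X_\tau$, grouped successively into blocks of levels $1,2,\dots$. A \emph{level-$n$ cut} is the first letter of a level-$n$ block. The \emph{path} of a $V$-letter lists, for each $n$, the type of the level-$n$ block containing it and the rank of this block in the next one.

The blocks containing a given letter cover $y$, unless its ranks are eventually all first or all last. In that case, if $T$ is minimal, the missing half-line is determined by the properness of $\theta$. If $T$ is not minimal, it is the limit of the adjacent gap stream. It is then $V$-free, the blocks of the parsing on that side are fictitious, and we call $y$ \emph{singular}. In all cases a path determines $y$ up to a shift.

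We call $y$ \emph{regular} if it has a parsing with an eventually periodic path. For each period there are finitely many orbits of regular points. The singular points are regular and form finitely many orbits. By (S1), the prefix and the suffix of a level-$n$ block cut out by an eventually periodic path are streams. Hence regular points are morphic. Moreover, the word between the origin of a regular point and the $k$-th level-$n$ cut on a non-singular side is a stream in $n$, for each fixed $k$.

\begin{lem}\label{lem:tower}
Let $T$ be a recurrent, non-minimal component of $\Omega(g)$ with a marking $V$. Then $T$ has a tower whose regular points are germs of $g$.
\end{lem}

\begin{proof}
Take a presentation $\phi\sigma^n(w)$. Let $\hat T$ be minimal among the components of $\Omega((\sigma^n(w))_n)$ whose image under $\phi$ generates $T$. The proper subshifts of $\hat T$ have $V$-free images. Since generating points of $T$ contain infinitely many $V$-letters, $\hat T$ is not isolated. By Proposition~\ref{prop:comp}, $\hat T=X_K$ for an exponential family $K$.

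The $K$-free points of $X_K$ form a proper subshift. So, by compactness, every $V$-letter of an image lies at bounded distance from the image of a $K$-letter. The converse also holds, because $\phi\sigma^j(c)$ contains a $V$-letter for some fixed $j$ and all $c\in K$.

Apply Lemma~\ref{lem:cut} to $\sigma^n(c)$, $c\in K$, with $K$ in the role of $V$. The resulting $\tau$ is primitive. After taking a power of $\sigma$ and discarding the first levels, each gap stream is constant or has the required form. Some are unbounded, since $T$ is not minimal. We now make three changes.

First, junctions carrying unbounded gap streams occur with bounded spacing, and they persist when $\tau$ is applied. Take as new types the finitely many configurations of types and constant gaps between two consecutive such junctions. All gap streams are now unbounded.

Second, record in each type the two adjacent junctions, keeping only the combinations that occur. The substitution remains primitive.

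Third, apply $\phi$. The image of a gap contains $V$-letters only within a bounded distance of its ends, and these ends stabilize. Discard the first levels and move each end by a bounded amount, so that the gaps become maximal $V$-free words.

This is a tower. Its blocks are cut out of the words $g_n$ by streams, so its regular points are germs of $g$.
\end{proof}

The construction is effective as soon as inclusions between components are decidable. We only use its effectivity after Corollary~\ref{cor:member}.

A tower need not have unique parsings. The next lemma is a sufficient substitute.

\begin{lem}\label{lem:beacon}
For each tower one can compute $c$ and, for each type $r$, a level-$m$ cut of $B_{m+c}(r)$ whose rank does not depend on $m$, with the following property. For large $m$, wherever the word $B_{m+c}(r)$ occurs in a point of $T$, this position is a level-$m$ cut of every parsing.
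\end{lem}

\begin{proof}
If $T$ is minimal, take a cut near the middle of $\theta^{m+c}(r)$ and use (M3). Otherwise, choose a gap stream $G$ of maximal growth, with maximal leading coefficient. For a computable $c'$ and all large $m$, the word $G_{m+c'}$ is longer than all gaps of level less than $m$ and all blocks of level $0$. Hence, as a maximal $V$-free factor, it can only be parsed as a gap of level at least $m$. It occurs in every $B_{m+c}(r)$ for a suitable $c$. Take the letter that follows it.
\end{proof}

We call this cut the \emph{beacon} of $B_{m+c}(r)$.

\subsection{Morphic points}

Give two $V$-free words the same \emph{$p$-colour} if they are equal, or if their lengths are at least $p$ and congruent modulo $p$. The \emph{$p$-skeleton} of a word or a sequence lists its $V$-letters, each with the colour of the $V$-free word that follows it. It is computed by a transducer. Let $Z_p$ be the subshift defined by the $p$-skeletons of the words of $\cL(T)$.

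\begin{lem}\label{lem:skeleton}
Let $T$ be an infinite recurrent component with a marking $V$. For all multiples $p$ of some integer, $Z_p$ is an aperiodic minimal morphic subshift.
\end{lem}

\begin{proof}
If $T$ is minimal, the $V$-free words are bounded. For large $p$ the skeleton then determines the point, and the claim is clear.

Otherwise take a tower. The colours of $G_k(r,i)$ are eventually periodic in $k$. Refine each type by the level of the following gap, taken modulo this eventual period. This gives a primitive substitution $\tilde\tau$ above $\tau$, and a non-erasing morphism $\pi$ such that $Z_p$ is generated by $\pi(X_{\tilde\tau})$. So $Z_p$ is minimal and morphic.

Along a progression independent of $p$, the words to the left and to the right of $G_n(r,1)$ in $B_{n+1}(r)$ converge. (Choose $r$ with $|\tau(r)|\ge2$.) The successive differences of $|G_n(r,1)|$ along this progression form a non-zero integer linear recurrence sequence. It is purely periodic and non-zero modulo a suitable prime. For the multiples $p$ of this prime, $Z_p$ contains two points differing at exactly one coordinate, so it is infinite.
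\end{proof}

\begin{lem}\label{lem:lift}
\leavevmode
\begin{enumerate}
\item A generating point of an infinite recurrent component is regular, in any tower, as soon as one of its halves is morphic.
\item In a morphic subshift, every point with a morphic half is morphic, and so is every point of an asymptotic pair.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove that a non-singular generating point $y$ is regular if its $p$-skeleton has a morphic tail $z$, where $Z_p$ is aperiodic. This implies (1).

Use $\tilde\tau$ and $\pi$ from the previous proof, or $\tilde\tau=\theta$ and $\pi=\mathrm{id}$ in the minimal case. Let $\mu$ be the dominant eigenvalue of $\tilde\tau$. A parsing of $y$ gives points $\rho^{(m)}\in X_{\tilde\tau}$, the sequences of types at level $m$.

Let $u_m$ be the prefix of $z$ of length $\lceil\mu^m\rceil$, and $D_m$ the derived sequence of $z$ on $u_m$. By (M3) there is $W$, independent of $m$, with the following property. For any $\rho\in X_{\tilde\tau}$, the word $\rho_{[0,W]}$ determines the list of return words to $u_m$ that start in the factor $\pi\tilde\tau^m(\rho_0)$ of $\pi\tilde\tau^m(\rho)$. This list is a word of bounded length on the alphabet of $D_m$, which has bounded size. Call $F_m$ the resulting rule.

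By (M1), the pair $(F_m,D_m)$ takes the same value at some $m_0$ and at infinitely many $m$. For these $m$, applying $F_{m_0}=F_m$ to $\rho^{(m)}$ gives a sequence sharing a tail with $D_m=D_{m_0}$. Hence $\pi\tilde\tau^{m_0}(\rho^{(m)})$ shares a tail with $z$.

The points of $X_{\tilde\tau}$ whose image shares a tail with $z$ lie in finitely many orbits. Indeed, take $s$ of them in distinct orbits, and shift them so that their images agree from the origin on, up to a bounded offset. Consider their factors on the intervals $[-j,N-j)$ with $\varepsilon N\le j\le2\varepsilon N$. For a small fixed $\varepsilon$ and large $N$, these are pairwise distinct. Two equal ones would give a forbidden power in $z$ if they aligned the images differently, and a common orbit otherwise. Linear complexity now bounds $s$.

By unique decomposition, $\rho^{(m)}$ and $\rho^{(m')}$ are therefore in the same orbit for some $m<m'$. So $\rho=\rho^{(m')}$ is a shift of $\tilde\tau^{m'-m}(\rho)$. Desubstitution acts on the positions of $\rho$ as a contraction, up to an additive constant. Hence the paths are eventually periodic.

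We turn to (2). Points generating a periodic or isolated component are morphic by Proposition~\ref{prop:comp}. With (1), this gives the first assertion.

Let $y\neq y'$ agree on a right half-line. If one of them is morphic, so is the other. Otherwise both are non-singular generating points of the same infinite recurrent component, namely the limit set of the common tail. For a suitable $p$, their $p$-skeletons form an asymptotic pair of $Z_p\simeq X_\theta$. The map $\theta$ permutes the finitely many orbits of $X_\theta$ that belong to asymptotic pairs. So these skeletons correspond to points that are shifts of their images under a power of $\theta$, and they are morphic. By the first part of the proof $y$ is regular, hence morphic after all.
\end{proof}

\section{Eventual equality of streams}\label{s:ev}

An \emph{exponential polynomial} is a finite sum $\sum P_i(n)\lambda_i^n$ with real algebraic coefficients and \emph{positive} algebraic $\lambda_i$. A non-zero one has no zero beyond a computable index. A sequence is \emph{tame} if it is, class by class, an exponential polynomial. Tameness of a linear recurrence sequence can be read from its characteristic roots.

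Lengths of streams need not be tame. We first show that suitably weighted lengths are.

\subsection{Tame weights}

\begin{lem}\label{lem:weights}
Let $T$ be an infinite component of $\Omega(g)$, and $V$ a marking of $T$ whose letters occur in no other component of $\Omega(g)$. If $T$ is isolated, assume that a generating point has only one $V$-letter.

Then a transducer can attach positive algebraic weights to the $V$-letters of the words $g_n$ so that the following holds. In any presentation of the weighted stream, the total weight of $\phi\sigma^n(c)$ is tame for every letter $c$.

Suppose moreover that $T$ is recurrent, with a tower of dominant eigenvalue $\mu$. Then the number of $V$-letters of $g_n$ is, class by class, a polynomial or of order $\mu^{\rho n}$ with $\rho>0$ rational. The second case occurs.
\end{lem}

\begin{proof}
If $T$ is isolated, no exponential family produces $V$-letters. Their number is then polynomial class by class, and the constant weight $1$ works.

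Let $T$ be recurrent, and identify $Z_p$ with $X_\theta$ by Lemma~\ref{lem:skeleton} and (M2). Let $\nu$ be the dominant eigenvalue of $\theta$. Let $\omega$ be a positive weight on its letters with $\omega(\theta(w))=\nu\,\omega(w)$. Label each $V$-letter of $g_n$ by applying a local rule for $Z_p\to X_\theta$ to the skeleton of $g_n$, with an arbitrary label where the rule is undefined. Give it the weight of its label.

Let $\mathcal G$ be the group of linear recurrence sequences modulo tame ones, and $E$ the shift of indices. Both $E$ and $E-1$ are injective on $\mathcal G$, since partial sums of tame sequences are tame. For a word $v$, let $[v]\in\mathcal G$ be the class of the weight of $\phi\sigma^n(v)$. Then $[\sigma(v)]=E[v]$.

We prove $[c]=0$ by induction along the relation ``occurs in the image of''. If $c$ is not in an exponential family, then $E[c]=0$ or $(E-1)[c]=0$, and we are done.

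Let $K$ be an exponential family producing $V$-letters. The image of $X_K$ generates $T$. Each $\phi\sigma^n(c)$, $c\in K$, occurs deep inside larger such words, so its labels form a word of $\cL(\theta)$.

Let $cvc\in\cL(X_K)$ with $c\in K$. The label word of $\phi\sigma^n(cvc)$ begins and ends with that of $\phi\sigma^n(c)$, and these two words have comparable lengths. By (M3), the label word of $\phi\sigma^n(cv)$ is thus a cyclic conjugate of some $\theta^h(v')$, with $|v'|$ bounded. So its weight $u_n$ belongs to $\nu^{\Z}\Phi$ for a finite set $\Phi$. The ratios $u_{n+1}/u_n$ are bounded above and below, so they take finitely many values. By (SML), $u_n$ is geometric class by class, with ratio a rational power of $\nu$. In particular $[cv]=0$.

Letters below $K$ have class $0$. It follows that there is $b\colon K\to\mathcal G$ such that $[c]=b(c')-b(c)$ whenever $c,c'$ are consecutive $K$-letters in $X_K$. Let $e(c)$ be the first $K$-letter of $\sigma(c)$. Since $e^2=e$,
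\[
E[c]=b(e(c'))-b(e(c))=E^2[c].
\]
Hence $[c]=0$.

The argument also shows that exponential families produce either no $V$-letter or a number of order $\nu^{\rho n}$. Sums and partial sums preserve the alternative between such an order and polynomial growth. Some exponential family produces $V$-letters, because $T$ is uncountable. Applied to the blocks of the tower, this shows that $\mu$ is a rational power of $\nu$.
\end{proof}

\subsection{A complete invariant}

Let $D_d$ be the ring of finite sums $\sum a\,t_1^{e_1}\cdots t_d^{e_d}$ with real algebraic coefficients and exponents. Let $\cR_d$ be defined in the same way, with exponential polynomials as exponents. Both are integral domains, being group algebras of torsion-free abelian groups. An element $r\in\cR_d$ has values $r(n)\in D_d$. If $r\ne0$, then $r(n)\neq0$ beyond a computable index.

A sequence in a free $D_d$-module is \emph{holonomic} if, class by class, it is a coordinate of a finite system $\mathbf v_{n+1}=M(n)\mathbf v_n$, with $M$ a matrix over $\cR_d$. Such sequences are closed under sums, shifts and multiplication by $\cR_d$. They are also closed under solving such systems with holonomic inhomogeneous terms.

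\begin{lem}\label{lem:holo}
It is decidable whether a holonomic sequence is eventually zero. If it is, one can compute an index from which it vanishes.
\end{lem}

\begin{proof}
If the system has size $s$, then $v_n,\dots,v_{n+s}$ are $\cR_d$-linear combinations of the $s$ coordinates of $\mathbf v_n$. This gives a non-trivial relation $\sum_jr_j(n)v_{n+j}=0$. Its extreme non-zero coefficients do not vanish beyond a computable index. From there on, $s$ consecutive zero terms force zeros both forwards and backwards.
\end{proof}

\begin{theo}\label{th:ev}
Given streams $g$ and $h$, it is decidable whether $g_n=h_n$ for all large $n$. If so, a threshold can be computed.
\end{theo}

\begin{proof}
We construct, for any stream $g$, an injective map $I$ on the set of all words such that $I(g_n)$ is holonomic. Applied to the interleaving of $g$ and $h$, this reduces the theorem to Lemma~\ref{lem:holo}. We use induction on the number of components of $\Omega(g)$.

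Suppose that all components are periodic, with common period $p$. By compactness there is $\ell$ such that every $g_n$ has period $p$ after removing $\ell$ letters at each end. A word $w$ of length at least $2(\ell+p)$ with this property is determined by its length and by its prefix $u$ and suffix $v$ of length $\ell+p$. Put $I(w)=|w|\,\mathbf e_{u,v}$ for these words and $I(w)=\mathbf e_w$ for all others, where the $\mathbf e$ are distinct basis vectors. By (S1) and (S3), $I(g_n)$ is holonomic.

Otherwise, let $T$ be an infinite component that is maximal for inclusion. Flag the occurrences of a long factor of a generating point. This gives a marking $V$ as in Lemma~\ref{lem:weights}. Attach the weights $\omega$ and apply Lemma~\ref{lem:cut}. The $V$-free streams that appear define a subshift with fewer components. Let $I'$ be an invariant for their interleaving, and let $t$ be a new variable.

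If the weighted version of $w$ is $\gamma_0v_1\gamma_1\cdots v_s\gamma_s$, where the $v_i$ are the $V$-letters, put
\[
I(w)=I'(\gamma_0)+\sum_{i=1}^st^{\omega(v_1\cdots v_i)}\bigl(\mathbf e_{v_i}+I'(\gamma_i)\bigr),
\]
with new basis vectors $\mathbf e_v$. The exponents are strictly increasing, so $I$ is injective. For a block, define $I^\circ$ by omitting $I'(\gamma_0)$ and $I'(\gamma_s)$. Let $\pi_i(n)$ be the weight of $B_n(r_1)\cdots B_n(r_i)$, which is tame. Then \eqref{eq:cut} gives
\[
I^\circ(B_{n+1}(r))=\sum_{i=1}^{l}t^{\pi_{i-1}(n)}I^\circ(B_n(r_i))+\sum_{i=1}^{l-1}t^{\pi_i(n)}I'(G_n(r,i)).
\]
So $I^\circ(B_n(r))$ is holonomic, and then so is $I(g_n)$.

To make this effective, enumerate all finite sequences of choices of flagged words, transducers and weights, ending with a choice of $p$ and $\ell$. The map $I$ is injective whatever the choices. The conditions that make it holonomic, namely tameness and the final periodicity, are decidable. We have just shown that some choice satisfies them.
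\end{proof}

We will need one special case explicitly. Let $\theta$ be primitive and aperiodic, with weight $\omega$ as above. For $w=w_1\cdots w_s$ put $F(w)=\sum_it^{\omega(w_1\cdots w_i)}\mathbf e_{w_i}$. Then $F$ is injective and
\begin{equation}\label{eq:F}
F(uv)=F(u)+t^{\omega(u)}F(v).
\end{equation}
If $\Omega(g)\subset X_\theta$, each letter can serve as its own label in the proofs above. Hence $\omega(g_n)$ is tame and $F(g_n)$ is holonomic.

\section{Decidability of the equality and inclusion problems}\label{s:equal}

\subsection{Common positions of two rays}

Call an increasing sequence $s$ of positions of a ray $x$ \emph{admissible} if $x_{[0,s(n))}$ and $x_{[s(n),s(n+1))}$ are streams. To compare two presentations of one ray, we look for positions that are admissible for both. The places where a record gap first appears do not depend on the presentation, and they serve this purpose.

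\begin{lem}\label{lem:records}
Let $a_0<a_1<\cdots$ be the positions of the $U$-letters of a ray $x$, and suppose that $a_{i+1}-a_i$ is unbounded. Let $b_0<b_1<\cdots$ be the positions of the $V$-letters of a ray $y$. One can compute finitely many pairs $(s,s')$ of admissible subsequences of $(a_i)$ and $(b_i)$ with the following property.

Suppose that there are integers $k$ and $\kappa_u$, $u\in U$, such that $b_{i+k}=a_i+\kappa_{x_{a_i}}$ for all large $i$. Then, for one of the pairs and all large $n$, $s(n)=a_i$ implies $s'(n)=b_{i+k}$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:cut} to a prefix stream of $x$. Up to a finite prefix, $x$ is the limit of blocks $B_n(a)$. After taking a power, each gap stream $j$ is constant or has strictly increasing lengths of a form given in (S3). The two $U$-letters that flank it do not depend on the level.

For an unbounded $j$, let $s_j(n)$ be the position preceding the first gap of stream $j$ and level $n$. This gap lies in $B_{n+c}(a)$ for a constant $c$. So $s_j$ is admissible, as is its restriction to any progression. It grows at least quadratically. Define $s'_{j'}(m)$ in the same way for $y$.

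Call $i$ a \emph{record} if $b_{i+k+1}-b_{i+k}$ exceeds all earlier differences. For large $i$, this difference depends only on the stream and the level of the gap of $x$ that follows $a_i$. So every large record satisfies $a_i=s_j(n)$ for some $j$ and $n$. Likewise $b_{i+k}=s'_{j'}(m)$ for some $j'$ and $m$.

The block $B_n(a)$ contains $O(n)$ records. It also contains at least a positive multiple of $n$ records, because the largest difference in $B_{n+c}(a)$ exceeds the largest in $B_n(a)$. The same holds for $y$. Thus the $l$-th record has levels $n$ and $m$ both comparable to $l$.

For some $j,j'$ and $u$, we therefore have $s'_{j'}(m)=s_j(n)+\kappa_u$, with $m=O(n)$, for a set of $n$ of positive upper density. By Lemma~\ref{lem:line}, infinitely many of these solutions lie on a computable line. By (SML), the equation holds for all large points of one of finitely many computable progressions on this line. List all these progressions for all $j,j'$.
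\end{proof}

\begin{theo}\label{th:tail}
Given rays $x$ and $y$, it is decidable whether $S^ix=S^jy$ for some $i,j$, and such a pair can be computed.
\end{theo}

\begin{proof}
By (M1) we may assume that neither ray is ultimately periodic. We decide whether $\Omega(x)$ is minimal by two parallel searches. If it is not, some word occurs infinitely often in $x$ with unbounded gaps, which Lemma~\ref{lem:cut} detects. If it is, all the points given by Proposition~\ref{prop:comp} are regular points of one minimal subshift, by Lemma~\ref{lem:lift}, and (M1) confirms this. We do the same for $y$.

\emph{Case 1: one limit set, say $\Omega(x)$, is not minimal.} In both rays, flag a word that recurs in $x$ with unbounded gaps. By Lemma~\ref{lem:records}, the rays share a tail if and only if one of the listed pairs satisfies $x_{[s(n),s(n+1))}=y_{[s'(n),s'(n+1))}$ for all large $n$. Theorem~\ref{th:ev} decides this.

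\emph{Case 2: both limit sets are minimal.} They must be equal, which (M4) decides. After recoding, we assume that both are $X_\theta$, with dominant eigenvalue $\mu$. Write $x=w\prod g_n$ and $y=w'\prod h_n$ as in Lemma~\ref{lem:pieces}. By Lemma~\ref{lem:weights}, after taking powers, $|g_n|$ and $|h_n|$ both have order $\mu^{qn}$ for some integer $q$. By Lemma~\ref{lem:lift}, each unbounded piece is a factor of a regular point, adjacent to its origin. We find these points by enumeration and (M1).

Suppose that $x_i=y_{i+\kappa}$ for all large $i$. In what follows, the constants $C$ and $\varepsilon$ are computable and independent of $\kappa$. For large $n$, a longest piece of $g_n$ overlaps a piece of some $h_{n+e}$, $|e|\le C$, on at least $\varepsilon\mu^{qn}$ letters. Let $\zeta$ and $\zeta'$ be the corresponding regular points. For $m=qn-C'$, with $C'$ computable, the middle third of the overlap contains a block of $\zeta$ of level $m+c$. Its beacon is a level-$m$ cut of both $\zeta$ and $\zeta'$. In each of them, it is at most a computable number of level-$m$ cuts away from the origin.

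We thus obtain a finite list of pairs $(J(n),J'(n))$ of candidate positions in $x$ and $y$. We keep those that lie inside their pieces with a margin proportional to $\mu^{qn}$, which (S3) decides class by class. The prefix $P_n=x_{[0,J(n))}$ is a prefix stream of $x$, ending at the origin of the piece, to which a stream of factors of $\zeta$ has been appended or from which one has been removed. By \eqref{eq:F}, $\omega(P_n)$ is tame and $F(P_n)$ is holonomic. The same holds for $J'$.

One pair satisfies $J'(n)-J(n)=\kappa$ infinitely often. By (SML), it does so along one of finitely many computable progressions. We take these progressions sparse enough for $J$ and $J'$ to increase, and reindex. It remains to test, for each of them, whether $x_{[J(n),J(n+1))}=y_{[J'(n),J'(n+1))}$ for all large $n$. The image under $F$ of the left side is $t^{-\omega(P_n)}(F(P_{n+1})-F(P_n))$, which is holonomic, and similarly on the right. Lemma~\ref{lem:holo} concludes.
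\end{proof}

\subsection{Proof of Theorem~\ref{th:equal}}

If $x$ is not ultimately periodic, the difference $i-j$ in Theorem~\ref{th:tail} is unique. Hence the equality of two rays is decidable. For the same reason, one can decide whether two morphic points are in the same orbit, and compute the shifts that relate them.

\begin{cor}\label{cor:member}
It is decidable whether a morphic point $x$ belongs to a morphic subshift $\Omega(g)$. Hence the inclusion of morphic subshifts is decidable.
\end{cor}

\begin{proof}
If $x\notin\Omega(g)$, some factor of $x$ shows it. Suppose $x\in\Omega(g)$, and let $T$ be the component it generates.

If $T$ is periodic or isolated, $x$ is a germ of $g$ by Proposition~\ref{prop:comp}. If $T$ is recurrent and not minimal, $x$ is a germ by Lemmas~\ref{lem:tower} and~\ref{lem:lift}. If $T$ is minimal and infinite, $x$ and some germ of $g$ are regular points of the same minimal morphic subshift.

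Each of these conclusions implies $x\in\Omega(g)$. Each can be confirmed by enumeration, since Theorem~\ref{th:ev} lets us enumerate the germs. For inclusion, test the points given by Proposition~\ref{prop:comp}.
\end{proof}

Finally, let $x$ and $y$ be rays. Let $Y$ be the orbit closure of $\cdots\#\#\,.\,y$, where $\#$ is a new letter. Then $\cL(x)\subset\cL(y)$ if and only if $x$ is the right half of a point of $Y$. By Lemma~\ref{lem:lift} such a point is morphic, so it can be found by enumeration. A failure of inclusion is shown by a word. This proves Theorem~\ref{th:equal}.\qed

From now on we can compute the components of a morphic subshift, their inclusions, their nature, markings and towers.

\subsection{Graphs of block maps}

\begin{prop}\label{prop:graph}
Given a morphic subshift $J$ over a product alphabet, it is decidable whether $J$ is the graph of a block map. If so, this map can be computed.
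\end{prop}

\begin{proof}
If $J$ is a graph, a local rule is found by enumeration. Otherwise the first projection is not injective. We show that it then identifies two distinct \emph{morphic} points of $J$. Such points can be found by enumeration.

If some fibre contains an asymptotic pair, Lemma~\ref{lem:lift} applies. Assume that none does. Then two distinct points of a fibre cannot agree on arbitrarily long windows, since we could shift to the first disagreement and take a limit. So the pairs of distinct points in a common fibre form a non-empty subshift $J'$.

If $J'$ is finite, its points are periodic. Otherwise $J'$ contains an asymptotic pair $(u,u'),(v,v')$. If $u=v$, then $u'$ and $v'$ would be an asymptotic pair in a fibre. So $u\ne v$, and similarly $u'\ne v'$. By Lemma~\ref{lem:lift}, both $u$ and $u'$ are morphic.
\end{proof}

\section{Decidability of the factorization}\label{s:factor}

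Say that a morphic subshift $X$ is \emph{solved} if we can compute, for every morphic $Y$, a list as in Theorem~\ref{th:hom}. If $X$ is a component, this amounts to computing a finite list of block maps up to powers of $S$. The reductions below are uniform, so they combine into one recursive algorithm.

\subsection{Gluing components}

\begin{lem}\label{lem:glue}
If all components of $X$ are solved, then $X$ is solved.
\end{lem}

\begin{proof}
A block map on $X$ is the same as a collection of block maps on its components $T$, compatible with the inclusions $T'\subset T$. Write these maps as $S^{k_T}\circ f_T$, where $f_T$ is taken from the list for $T$. Compatibility can be tested at a morphic point $x$ generating $T'$.

The points $f_T(x)$ and $f_{T'}(x)$ must be in the same orbit. If they are not periodic, compatibility fixes the value of $k_T-k_{T'}$. If they are periodic, it is a congruence modulo a divisor of $L$. These conditions are computable. Once the $f_T$ and the residues of the $k_T$ modulo $L$ are chosen, the solutions form the empty set or exactly one family $(f^{(k)})_k$. A local rule for $f$ is found by enumeration.
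\end{proof}

\subsection{Images of rays}

\begin{lem}\label{lem:ray}
Let $x$ and $y$ be rays, and suppose that $\Omega(x)$ is solved. One can decide whether some local rule maps $x$ to $y$ up to finitely many letters, and compute one if so.
\end{lem}

\begin{proof}
Take $Y=\Omega(y)$. For each listed map $f$ from $\Omega(x)$ onto $Y$, we must look for $k$ such that $f^{(k)}(x)$ and $y$ eventually agree.

If $Y$ is periodic, $f$ has no cluster. If $Y$ has no periodic point, $f$ has one cluster, since the limit set of a ray is not a disjoint union of two non-empty subshifts. In both cases it suffices to apply Theorem~\ref{th:tail} to $f(x)$ and $y$.

Otherwise, call a position $j$ of a sequence $z$ \emph{active} if $z_j\ne z_{j+L}$. Let $A_i$ be the set of points of the cluster $N_i$ whose image under $f$ is active at $0$. These are computable disjoint clopen subsets of $\Omega(x)$. Mark the visits of $x$ to $A_i$ with the type $i$.

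Every type occurs infinitely often, the marked positions have unbounded gaps, and different types are eventually far apart. The large active positions of $f^{(k)}(x)$ are the numbers $a+\kappa_i$, where $a$ has type $i$ and $\kappa_i=-Lk_i$.

If $f^{(k)}(x)$ and $y$ eventually agree, Lemma~\ref{lem:records} therefore gives one of finitely many pairs $(s,s')$ such that, for all large $n$,
\begin{equation}\label{eq:moment}
\sum_{\substack{s'(n)<b\le s'(n+1)\\ b\text{ active in }y}}b^2\;=\;\sum_i\sum_{\substack{s(n)<a\le s(n+1)\\ a\text{ of type }i}}(a+\kappa_i)^2 .
\end{equation}
Expand the squares. By (S3), both sides are linear combinations of linear recurrence sequences that do not depend on $k$. From a computable index $n_0$ on, these sequences satisfy a common recurrence with non-zero constant coefficient. So \eqref{eq:moment} holds for all $n\ge n_0$.

Sum \eqref{eq:moment} from $n_0$ until every type has appeared. The left side is a known integer, and it bounds every $(a+\kappa_i)^2$ on the right. This leaves finitely many $k$, which we test by Theorem~\ref{th:tail}.
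\end{proof}

\subsection{Bounding the period of a path}

Consider a tower with dominant eigenvalue $\mu$, and number the $V$-letters of a parsing consecutively. The next lemma says that cuts located by a linear recurrence sequence force a periodic path.

\begin{lem}\label{lem:chain}
Let $\delta$ be an integer linear recurrence sequence with $|\delta(h)|\le C\mu^{qh}$. One can compute $P$ such that the following holds for every large enough $h_0$ and every $H\le\infty$. If the letter numbered $\iota+\delta(h)$ is a level-$qh$ cut for all $h_0\le h\le H$, then the path of the letter numbered $\iota$ has period $P$ between the levels $qh_0+P$ and $qH-P$.
\end{lem}

\begin{proof}
For a word $w$ of types, let $\nu_h(w)$ be the number of $V$-letters in the corresponding level-$qh$ blocks. Replacing $q$ by a multiple, we assume that $\min_r\nu_{h+1}(r)\ge2\max_r\nu_h(r)$ for large $h$.

Consider the window formed by $W$ level-$qh$ blocks on each side of the cut $\iota+\delta(h)$. For a computable $W$, it contains the letter $\iota$ and is contained in the next window. Let $s_h\in R^{2W}$ be its word of types. Then $s_h$ is a factor of $\tau^q(s_{h+1})$. The word $w$ between the two centres satisfies
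\[
\delta(h+1)-\delta(h)=\pm\nu_h(w),
\]
and different locations of $s_h$ give different right-hand sides.

There are finitely many such equations. By (SML), for large $h$, each of them holds exactly on a union of classes modulo a computable $M$. So $s_h$ and its location are functions of $s_{h+1}$ and of $h$ modulo $M$. Going down from $H$, they become periodic after at most $M|R|^{2W}$ steps, with a period $p\le M|R|^{2W}$. If $H=\infty$, they are periodic throughout.

In the periodic range, let $i_h\in\{1,\dots,2W\}$ be the index of the block containing $\iota$. Along a class modulo $p$, we have $i_{h+p}=\gamma(i_h)$ for a fixed non-decreasing map $\gamma$. So $i_h$ is constant after at most $2W$ steps, and from then on the path has period $qp$. Take for $P$ a large multiple of all possible values of $qp$.
\end{proof}

\begin{lem}\label{lem:cand}
Let $x$ be a morphic point such that $\Omega(x^+)$ is solved, and let $Y$ be a morphic subshift. One can compute finitely many morphic points of $Y$ whose orbits contain the images of $x$ under all block maps from its orbit closure into $Y$.
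\end{lem}

\begin{proof}
Let $y$ be such an image and $T$ the component it generates. There are finitely many possible orbits when $T$ is periodic or isolated, or when $y$ is singular. In the remaining case $\Omega(y^+)=T$. We fix a tower for $T$ and bound the period of a path of $y$.

On $\Omega(x^+)$ the block map is some $f^{(k)}$, where $f$ belongs to a finite list and is onto $T$. Put $z=f(x^+)$. As in the proof of Lemma~\ref{lem:ray}, the $V$-letters of $y^+$ are eventually those of $z$, each moved by an amount depending on its cluster, and their order is preserved. So corresponding $V$-letters have numbers differing by a constant $\iota$.

Apply Lemma~\ref{lem:pieces} to the ray $(x^+,z)$. By Lemma~\ref{lem:weights}, after taking a power, the number of $V$-letters of $z$ up to the $n$-th factor has order $\mu^{qn}$. So does the number of $V$-letters in one of the pieces.

This piece is a factor of a single point $(x',\zeta)$, where $\zeta=f(x')$, adjacent to its origin. By Lemma~\ref{lem:lift} the point $\zeta$ is regular, and we find it by enumeration. Since $f^{(k)}(x')$ is a shift of $\zeta$, the piece also appears in $y$, up to a bounded shift and bounded margins.

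For a computable $C$, the second block of $\zeta$ of level $q(n-C)+c$, counted from the origin, lies well inside the piece. Let $\delta(n-C)$ be the number of its beacon among the $V$-letters of $z$. This is a computable linear recurrence sequence, and $\delta(h)=O(\mu^{qh})$. By Lemma~\ref{lem:beacon}, the letter of $y$ numbered $\iota+\delta(h)$ is a level-$qh$ cut for all large $h$. Lemma~\ref{lem:chain} shows that $y$ is regular, with a computable period independent of $k$.
\end{proof}

\subsection{Recurrent components}

\begin{prop}\label{prop:rec}
Let $X$ be a recurrent component which is not minimal. If all morphic subshifts with fewer recurrent components are solved, then $X$ is solved.
\end{prop}

\begin{proof}
Fix a tower for $X$, with blocks $B$ and gaps $G$. Each singular point has a half whose limit set lies in $X_0$. So Lemma~\ref{lem:cand} gives finitely many candidates for its image in $Y$, up to a shift.

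Choose a singular point $x$ such that $x^+$ is an increasing union of blocks starting at $0$. Then $\Omega(x^+)=X$, and a block map is determined by the image of $x$. Let $y$ be a candidate for this image. It suffices either to show that no block map sends $x$ to $y$, or to present $(x^+,y^+)$ as a ray. In the second case Proposition~\ref{prop:graph}, applied to $\Omega(x^+,y^+)$, finds the map if there is one.

If $y$ is periodic, $(x^+,y^+)$ is a ray. Otherwise we may assume that $y$ generates $T=\Omega(y^+)$, as this is necessary. Fix a tower for $T$, with marking $V$ and dominant eigenvalue $\mu$. The point $y$ is regular. Shift it so that $y_0\in V$ and the blocks containing $y_0$ cover $y^+$. Let $e(m)$ be the right end of the level-$m$ block containing $y_0$.

We now derive three decidable conditions that are necessary for the existence of $f$ with $f(x)=y$.

\smallskip
\emph{Step 1: the factors of $y$ facing the blocks of $x$ are streams.}
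For each type $r$, consider the first block of type $r$ in $x^+$ at levels $n$ and $n+1$, and the level-$n$ blocks that compose the latter. Their endpoints form finitely many sequences $d(n)$. Class by class, each is zero or has the exponential order of $|B_n(r)|$. Let $m=m(n)$ be least such that $e(m)$ exceeds twice all the $d(n)$. Then $m=O(n)$.

Fix a non-zero sequence $d$. Class by class, $S^{d(n)}x$ converges to a singular point $x'$. On the side of the block ending or starting at $d(n)$, the two agree on a window containing a copy of the first level-$(n-C)$ block of $x^+$. Here and below, constants named $C$ are computable and independent of $f$.

So, up to bounded margins, $S^{d(n)}y$ agrees with $f(x')$ on a window containing a copy of $y_{[0,e(m-C_1))}$. The number of $V$-letters in this window is at least a computable multiple of $\mu^m$.

The point $f(x')$ is a shift of one of finitely many known regular points $y'$, which we take with $y'_0\in V$. Let $\iota$ be the number of the letter of $y$ corresponding to $y'_0$. This letter is at bounded distance from $d(n)$. Let $\delta(h)$ be the number in $y'$ of the beacon of the second level-$(h+c)$ block on the relevant side. By Lemma~\ref{lem:beacon}, the letter $\iota+\delta(h)$ of $y$ is a level-$h$ cut for $h_0\le h\le m-C_2$, where $h_0$ does not depend on $n$. By Lemma~\ref{lem:chain}, the path of $\iota$ has a computable period $P$ between the levels $h_0+P$ and $m-C_3$.

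Continue this periodic pattern down to level $0$. This moves the position by a bounded amount. Hence $d(n)=\ell(m)+O(1)$, where $\ell(m)$ is the position in the level-$m$ block containing $y_0$ that is given by $C_3$ arbitrary steps followed by a path of period $P$. These sequences $\ell$ form a computable finite list.

Every large $n$ is matched in this way. By Lemma~\ref{lem:line} and (SML), it follows that, class by class, $d(n)-\ell(\rho n+\rho')$ is eventually constant for some $\ell$ in the list and one of finitely many computable lines. This is our first condition, and it is decidable.

When it holds, the factors of $y$ between the positions $d(n)$ are computable streams. Indeed, up to bounded changes, such a factor is a suffix of a block cut out by a periodic path, then a bounded product of blocks and gaps, then a prefix of a block cut out by a periodic path.

\smallskip
\emph{Step 2: blocks of the same type face the same word.}
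Let $Y_n(r)$ be the factor of $y$ facing the first level-$n$ block of type $r$. Let $\Gamma_n(r,i)$ be the factor facing the gap $G_n(r,i)$ in the first level-$(n+1)$ block of type $r$.

The type of a block determines the adjacent gap streams, whose ends stabilize. So, for large $n$, it determines the neighbourhood of the block that $f$ reads. Therefore, for all large $n$,
\begin{equation}\label{eq:copy}
Y_{n+1}(r)=Y_n(r_1)\,\Gamma_n(r,1)\,Y_n(r_2)\cdots Y_n(r_l)\quad\text{when }\tau(r)=r_1\cdots r_l.
\end{equation}
This is our second condition. It is decidable by Theorem~\ref{th:ev}.

\smallskip
\emph{Step 3: the gaps.}
The words on both sides of $G_n(r,i)$ converge along the classes modulo some integer $p$. Let $\#_{r,i,n}$ be new letters, depending on $n$ only modulo $p$. Consider the rays
\[
\xi=\prod_n\prod_{(r,i)}\#_{r,i,n}\,G_n(r,i)\,\#_{r,i,n},\qquad
\eta=\prod_n\prod_{(r,i)}\#_{r,i,n}\,\Gamma_n(r,i)\,\#_{r,i,n}.
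\]
If $f$ exists, some local rule maps $\xi$ to $\eta$ up to finitely many letters, since the new letters supply the missing context. This is our third condition.

The gap lengths tend to infinity, so the components of $\Omega(\xi)$ containing a new letter are isolated. The others lie in $X_0$. Thus $\Omega(\xi)$ has fewer recurrent components than $X$, and Lemma~\ref{lem:ray} decides the condition.

\smallskip
Suppose that the three conditions hold. By the third, each $(G_n(r,i),\Gamma_n(r,i))$ is a stream over the product alphabet. By \eqref{eq:cut}, \eqref{eq:copy} and (S1), so is each $(B_n(r),Y_n(r))$. Hence $(x^+,y^+)$ is a computable ray, as required.
\end{proof}

\subsection{Proof of Theorems~\ref{th:hom} and~\ref{th:main}}

We solve every morphic subshift $X$ by lexicographic induction on the number of its recurrent components, and then on the number of all its components.

If $X$ is not itself a component, its components are solved by induction, and Lemma~\ref{lem:glue} applies. If $X$ is minimal, apply (M4) to $X$ and each minimal component of $Y$. If $X$ is recurrent and not minimal, apply Proposition~\ref{prop:rec}.

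Let $X$ be isolated, and generated by the morphic point $x$. The limit sets of $x^+$ and $x^-$ are proper subshifts of $X$, so they are solved. Lemma~\ref{lem:cand} gives finitely many candidates $y$ for the image of $x$, up to a shift. For each of them, Lemma~\ref{lem:ray} decides whether $y^+$ and $y^-$ are eventually local images of $x^+$ and $x^-$. This is necessary. When it holds, $(x,y)$ is a computable morphic point, and Proposition~\ref{prop:graph} decides whether its orbit closure is the graph of a block map. This proves Theorem~\ref{th:hom}.

The maps $f$ and $f^{(k)}$ have the same image. They are also injective or not together. Indeed, suppose that $f$ is injective and $f^{(k)}(x)=f^{(k)}(x')$. Then $f(x)$ and $f(x')$ are in the same orbit, hence so are $x$ and $x'$. The same power of $S$ is thus applied to $f(x)$ and $f(x')$, and $x=x'$. The converse is symmetric.

It therefore suffices to test $f_1,\dots,f_s$. Surjectivity is decidable by Corollary~\ref{cor:member}. Injectivity is decidable by Proposition~\ref{prop:graph}, applied to $\{(f_j(x),x)\mid x\in X\}$. This proves Theorem~\ref{th:main}.\qed

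\begin{cor}
The automorphism group of a morphic subshift has a subgroup of finite index isomorphic to $\Z^d$, where $d$ is the number of clusters of the identity.
\end{cor}

\begin{proof}
The maps $\mathrm{id}^{(k)}$ form a group isomorphic to $\Z^d$. An automorphism $f$ has the same clusters as the identity, and $f^{(k)}=f\circ\mathrm{id}^{(k)}$. Apply Theorem~\ref{th:hom}.
\end{proof}

\section{Other decidability problems}\label{s:open}

Our algorithms rely on enumerations, and we give no bound on their running time. It would be interesting to have one, already for the equality of two morphic sequences.

Theorem~\ref{th:hom} needs the target subshift as an input. It therefore does not produce the list of all aperiodic subshift factors of a minimal morphic subshift, which is asked for in \cite[Section 10.5]{DL}. Nor do we address the questions on orbit equivalence and on tilings raised there.

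\begin{thebibliography}{99}

\bibitem{AS} J.-P. Allouche and J. Shallit, \emph{Automatic Sequences}, Cambridge University Press, 2003.

\bibitem{Bar} L. Bartholdi, Automatic actions I. Bounded automata and orbits, arXiv:2606.08101.

\bibitem{BPR} M.-P. B\'eal, D. Perrin and A. Restivo, Decidable problems in substitution shifts, arXiv:2112.14499.

\bibitem{BM} J. Berstel and M. Mignotte, Deux propri\'et\'es d\'ecidables des suites r\'ecurrentes lin\'eaires, \emph{Bull. Soc. Math. France} 104 (1976).

\bibitem{BR} J. Berstel and C. Reutenauer, \emph{Noncommutative Rational Series with Applications}, Cambridge University Press, 2011.

\bibitem{BSTY} V. Berth\'e, W. Steiner, J. Thuswaldner and R. Yassawi, Recognizability for sequences of morphisms, \emph{Ergodic Theory Dynam. Systems} 39 (2019).

\bibitem{BKK} J. Byszewski, J. Konieczny and E. Krawczyk, Substitutive systems and a finitary version of Cobham's theorem, arXiv:1908.11244.

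\bibitem{CL} C. Cabezas and J. Leroy, Decidability of the isomorphism problem between multidimensional substitutive subshifts, arXiv:2403.11357.

\bibitem{CDK} E. Coven, M. Dekking and M. Keane, Topological conjugacy of constant length substitution dynamical systems, arXiv:1401.0126.

\bibitem{CQY} E. Coven, A. Quas and R. Yassawi, Computing automorphism groups of shifts using atypical equivalence classes, \emph{Discrete Analysis} (2016).

\bibitem{Cu} K. Culik II, The ultimate equivalence problem for D0L systems, \emph{Acta Inform.} 10 (1978), 79--84.

\bibitem{CH} K. Culik II and T. Harju, The $\omega$-sequence equivalence problem for D0L systems is decidable, \emph{J. ACM} 31 (1984), 282--298.

\bibitem{Dek} F. M. Dekking, Iteration of maps by an automaton, \emph{Discrete Math.} 126 (1994).

\bibitem{Du12} F. Durand, HD0L $\omega$-equivalence and periodicity problems in the primitive case, \emph{Unif. Distrib. Theory} 7 (2012); arXiv:1111.0650.

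\bibitem{Du13a} F. Durand, Decidability of the HD0L ultimate periodicity problem, \emph{RAIRO Theor. Inform. Appl.} 47 (2013), 201--214.

\bibitem{Du13b} F. Durand, Decidability of uniform recurrence of morphic sequences, \emph{Internat. J. Found. Comput. Sci.} 24 (2013); arXiv:1204.5393.

\bibitem{DHS} F. Durand, B. Host and C. Skau, Substitutional dynamical systems, Bratteli diagrams and dimension groups, \emph{Ergodic Theory Dynam. Systems} 19 (1999).

\bibitem{DL17} F. Durand and J. Leroy, The constant of recognizability is computable for primitive morphisms, \emph{J. Integer Seq.} 20 (2017).

\bibitem{DL} F. Durand and J. Leroy, Decidability of isomorphism and factorization between minimal substitution subshifts, \emph{Discrete Analysis} 2022:7; arXiv:1806.04891.

\bibitem{ER} A. Ehrenfeucht and G. Rozenberg, Elementary homomorphisms and a solution of the D0L sequence equivalence problem, \emph{Theoret. Comput. Sci.} 7 (1978).

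\bibitem{Fa1} I. Fagnot, Sur les facteurs des mots automatiques, \emph{Theoret. Comput. Sci.} 172 (1997).

\bibitem{Fa2} I. Fagnot, On the subword equivalence problem for morphic words, \emph{Discrete Appl. Math.} 75 (1997).

\bibitem{HZ} C. Holton and L. Q. Zamboni, Directed graphs and substitutions, \emph{Theory Comput. Syst.} 34 (2001).

\bibitem{Kr} E. Krawczyk, Quasi-fixed points of substitutive systems, arXiv:2412.01974.

\bibitem{Mo} B. Moss\'e, Reconnaissabilit\'e des substitutions et complexit\'e des suites automatiques, \emph{Bull. Soc. Math. France} 124 (1996).

\bibitem{Qu} M. Queff\'elec, \emph{Substitution Dynamical Systems: Spectral Analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.

\bibitem{ST} V. Salo and I. T\"orm\"a, Block maps between primitive uniform and Pisot substitutions, \emph{Ergodic Theory Dynam. Systems} 35 (2015).

\bibitem{Zan} H. Zantema, Equality of morphic sequences, arXiv:2407.15721.

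\end{thebibliography}

\end{document}
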